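\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The complex orchard problem]{The orchard problem in the complex plane and modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for large $n$, a set of $n$ points in $\CC\PP^2$ has at most $(n(n-3)+2\gcd(n,9))/6$ lines through three or more of its points. The extremal sets are torsion subgroups of cubic curves, so they are parametrized by modular curves. We also prove a complex version of the Green--Tao structure theorem for sets with few ordinary lines and boundedly many points on a line. Such a set has at least $n-9$ ordinary lines when $n$ is large, and quadratically many if it is defined over a number field of bounded degree.
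\end{abstract}

\maketitle

\section{Introduction}

Three points of a plane cubic, with a flex as origin, are collinear exactly when their sum is zero. A subgroup of order $n$ is therefore a point arrangement in which all but at most $n$ pairs of points lie on a $3$-point line. A cyclic subgroup realizes the matroid $\cT_n$ on $\ZZ/n\ZZ$ whose non-bases are the zero-sum triples. Borisov and Roulleau \cite{BR} showed that for $n\geq10$ the complex realization space of $\cT_n$ is an open subset of the modular curve $X_1(n)$, and Baker \cite{Baker} extended this to $\ZZ[1/n]$.

\smallskip
In these results the group law is built into the matroid. We show here that the number of collinear triples alone is enough to force the cubic and its torsion subgroup.

\smallskip
For a finite set $P\subset\CC\PP^2$, let $t_m$ be the number of lines containing exactly $m$ points of $P$, and let $t_{\geq3}=t_3+t_4+\cdots$. The lines counted by $t_2$ are called ordinary. Sylvester's orchard problem asks for the maximum of $t_3$ when $|P|=n$. In the real plane, Green and Tao \cite{GT} proved that for large $n$ it is $\lfloor n(n-3)/6\rfloor+1$, as conjectured in \cite{BGS}. Their proof starts from Euler's formula for the dual line arrangement, which has no complex counterpart. Over $\CC$, to our knowledge, the published upper bounds for large $n$ come from counting pairs of points, see \cite{Dum,KST}. They leave open whether there are infinitely many line arrangements with only triple points, a question raised by Urz\'ua \cite{Urzua}. Our first result is the following.

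\begin{thm}\label{thm:orchard}
Let $n$ be sufficiently large. Every set $P$ of $n$ points in $\CC\PP^2$ satisfies
\[
t_{\geq3}\leq\frac{n(n-3)+2\gcd(n,9)}6 .
\]
Equality holds if and only if $P$ is a subgroup of the smooth locus of an irreducible cubic, with a flex as origin, and $P$ contains $\gcd(n,9)$ flexes.
\end{thm}

This is the real maximum when $9\nmid n$, and it exceeds the real maximum by two when $9\mid n$.

\smallskip
By a \emph{cubic coset} we mean a coset $H+s$ of a finite subgroup $H$ of the smooth locus of an irreducible cubic, with a flex as origin, such that $3s\in H$.

\begin{thm}\label{thm:ordinary}
For every $k$ there are $\varepsilon>0$ and $n_0$ with the following property. Let $P\subset\CC\PP^2$ have $n\geq n_0$ points, at most $k$ on any line.
\begin{enumerate}
\item If $t_2\leq\varepsilon n^2$, then $P$ differs from a cubic coset in at most $3+3t_2/n$ points.
\item One has $t_2\geq n-9$, with equality if and only if $P$ is a subgroup of a smooth cubic containing its nine flexes.
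\end{enumerate}
\end{thm}

In particular, complex line arrangements with no double point and with bounded multiplicities have a bounded number of lines. Some hypothesis on long lines is needed, since the Ceva configurations have $t_2=0$. We do not classify the configurations with $t_2=0$ and arbitrarily long lines. Our proof also gives no explicit value for $n_0$.

\begin{cor}\label{cor:modular}
\begin{enumerate}
\item For large squarefree $n$, the sets of $n$ points maximizing $t_3$ are exactly the realizations of $\cT_n$. Once labeled, they are thus parametrized, up to projective equivalence, by the open subset of $X_1(n)$ found in \cite{BR}.
\item For every $k$ there is $\varepsilon>0$ such that, for every $d$ and all $n\geq n_0(k,d)$, the following holds. A set of $n$ points of the plane with coordinates in a number field of degree $d$, at most $k$ on a line, has at least $\varepsilon n^2$ ordinary lines.
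\end{enumerate}
\end{cor}

These results rest on the following theorem, whose proof takes up most of the paper.

\begin{thm}\label{thm:dense}
For all $c>0$ and $k$ there are $\delta>0$ and $n_0$ with the following property. If $P\subset\CC\PP^2$ has $n\geq n_0$ points, at most $k$ on any line, then every family of at least $cn^2$ collinear triples of $P$ contains $\delta n^2$ triples lying on one irreducible cubic.
\end{thm}

In the real plane, statements of this kind were conjectured by Elekes and Szab\'o \cite{ES} and asked for by Green \cite[Problem 69]{Green}. The real case of Theorem \ref{thm:dense} is proved in the recent preprint \cite{CT}, which is the closest earlier work. We know that paper only through its statements. We do not use it, and we claim no priority for ideas that the two proofs may share. For complex points already lying on a curve of bounded degree, see \cite{RSZ}. For ordinary lines in complex spaces of dimension at least three, see \cite{KL}.

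\smallskip
Several ingredients have known origins. Dense arrangements were shown to contain small dense pieces by Solymosi \cite{Sol}. Bundles of nearly parallel complex lines appear in T\'oth's work \cite{Toth}. The use of Chasles' theorem and the plan of the final count follow \cite{GT}, and Lemma \ref{lem:affine} is a form of a theorem of Elekes \cite{Elekes}.

\smallskip
The paper is organized as follows. In Section \ref{sec:prelim} we check that a counterexample to Theorem \ref{thm:dense} has no dense part governed by an abelian group. In Section \ref{sec:cells} we cut the dual arrangement into cells and show that a typical large cell is again a counterexample. In Section \ref{sec:parallel} we use this to limit the ways in which realizations of a counterexample can degenerate. Section \ref{sec:rigid} uses heights over function fields to prove that the linear relations in small cells are defined over $\overline\QQ$. In Section \ref{sec:number}, heights over number fields produce an abelian group after all, which proves Theorem \ref{thm:dense}. Section \ref{sec:app} contains the proofs of the other results.

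\section{Preliminaries on triple systems and cubic curves}\label{sec:prelim}

\subsection{Conventions}
We work in a countably saturated nonstandard universe. A number is \emph{finite} if it is bounded by a standard one. We write $X=O(Y)$ or $Y\gtrsim X$ if $X/Y$ is finite, $X=o(Y)$ if it is infinitesimal, and $X\asymp Y$ if $X=O(Y)$ and $Y=O(X)$. The words ``null'' and ``almost every'' refer to the normalized Loeb counting measure. A set of positive measure contains an internal set of positive measure. An internal property of all large finite integers holds for some infinite integer (overspill). An internal property of all infinite integers holds for all large finite ones (underspill).

\subsection{Systems and realizations}
A \emph{system} is a set $T\subset A\times B\times C$ of triples $(p,q,r)$ in which any two entries determine the third. The three \emph{classes} $A,B,C$ are disjoint, and each of their elements occurs in a triple. A hyperfinite system with $n$ elements is \emph{dense} if $n$ is infinite and $|T|\asymp n^2$. A dense subsystem is an internal subset of positive measure. By repeatedly deleting elements of small degree, one obtains a dense subsystem in which each element lies in $\asymp n$ triples. We call this \emph{pruning}.

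\smallskip
A \emph{realization} assigns to the elements pairwise non-proportional nonzero vectors in a complex vector space, so that each triple spans a plane and distinct triples span distinct planes. We use the same letter for an element, its vector and its projective point. A general projection to $\CC^3$ gives a \emph{planar} realization.

\begin{definition}
Fix a standard integer $k$. A dense system is \emph{wild} if it has a planar realization with at most $k$ points on a line, in which every cubic contains only $o(n^2)$ triples.
\end{definition}

Wildness is a property of the abstract system, and we will also use its other realizations, which may have long lines. It passes to dense subsystems. If Theorem \ref{thm:dense} fails, take an ultraproduct of counterexamples, keep one triple on each line, and split the points at random into three classes. The result is a wild system. So we have to prove that \emph{wild systems do not exist}.

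\begin{lemma}\label{lem:atom}
A dense system has a dense subsystem in which every element of $A$ shares a triple with one fixed $q_0\in B$. In particular, if $u$ is an internal positive function on the elements and $u(p)\asymp u(q)$ for all triples, then $u(p)\asymp u(q)\asymp u_0$ on a dense subsystem, for a constant $u_0$.
\end{lemma}

\begin{proof}
For each $q_0$, count the triples whose first entry shares a triple with $q_0$. The sum of these numbers is $\sum_p(\deg p)^2\asymp n^3$.
\end{proof}

\subsection{Group systems}
A \emph{group system} is one whose three classes can each be labeled injectively by elements of $\CC$, or of $\CC^*$, so that the labels of every triple add, or multiply, to the identity.

\begin{lemma}\label{lem:group}
A group system is not wild.
\end{lemma}

\begin{proof}
We write the group additively. By the Balog--Szemer\'edi--Gowers theorem and the theorem of Green and Ruzsa \cite{GR}, we may assume that $A$ and $B$ lie in translates of a proper coset progression of finite rank and size $O(n)$. Finite subgroups of our group are cyclic. Hence this progression is a disjoint union of arithmetic progressions of infinite length with a common difference. Put $N=10k+10$. We apply the two-dimensional Szemer\'edi theorem \cite{FK} in boxes of large finite size. It gives an element $d$ of infinite order, in the sense that no finite multiple of $d$ vanishes, and $\asymp n^2$ pairs $(a,b)$ such that
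\[
(a_i,b_j,c_l)=(a+id,\ b+jd,\ -a-b+ld)\in T
\]
whenever $i+j+l=0$ and $|i|,|j|,|l|\leq N$.

\smallskip
Consider the realization in the definition of wildness. To each interior index $(i,j,l)$ attach the nine points $a_{i+e},b_{j+e},c_{l+e}$ with $|e|\leq1$. They are the intersection of two triples of lines, so by Chasles' theorem a cubic through eight of them contains the ninth. Two adjacent indices share seven points, so some cubic contains the points attached to both. A common neighbor of two adjacent indices brings only one new point. Therefore this cubic contains the whole grid. It is irreducible, since otherwise each of the more than $3N^2$ triples of the grid would contain one of at most $3k$ points on its linear components.

\smallskip
By B\'ezout's theorem the cubic is determined by $a$, and also by $b$. By Lemma \ref{lem:atom} it is the same for $\asymp n^2$ pairs $(a,b)$, which contradicts wildness.
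\end{proof}

\begin{lemma}\label{lem:affine}
A wild system has no realization by lines of $\CC^2$, concurrent in each triple, in which $A$ consists of vertical lines, $B$ of horizontal lines, and $C$ of lines of other directions.
\end{lemma}

\begin{proof}
View $A$ and $B$ as subsets of $\CC$, and $C$ as a set of affine maps. After pruning, each $g\in C$ maps $\asymp n$ elements of $A$ into $B$. By Cauchy--Schwarz, for $\asymp n^2$ pairs $g,g'$ the map $g^{-1}g'$ sends $\asymp n$ elements of $A$ into $A$. There are only $O(n)$ such maps, by the complex Szemer\'edi--Trotter theorem \cite{Toth,Zahl}. By \cite{Tao}, a positive proportion of $C$ lies in a translate of an $O(1)$-approximate group. Such a subset of $GL_2(\CC)$ is covered by $O(1)$ cosets of a nilpotent subgroup \cite{BGT}. A nilpotent group of affine maps consists of translations, or of dilations with a common center. Thus we get a dense group subsystem, contrary to Lemma \ref{lem:group}.
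\end{proof}

\section{Cells of line arrangements}\label{sec:cells}

Fix a small standard $\eta>0$. An \emph{arrangement} of a dense system $T$ assigns to each element $e$ a line $L_e\subset\CC^2$, so that the lines of each triple are concurrent. We require that $L_e$ have an equation whose linear part is within $\eta$ of $X$, $Y$ or $X+Y$, according to the class of $e$. Different elements may have the same line. An arrangement is a \emph{chart} if the equations form a realization. We write $x$ both for a triple and for the common point of its lines, its \emph{vertex}. Two lines of different classes which meet a closed ball $B(z,\rho)$ cross in $B(z,10\rho)$.

\smallskip
Let $M(z,\rho)$ be the number of elements whose lines meet $B(z,\rho)$. The \emph{cell} $T(z,\rho)$ is the set of triples with vertex in this ball, so that $|T(z,\rho)|\leq M(z,\rho)^2$. Let $\rho_K(z)$ be the least $\rho$ with $M(z,\rho)\geq K$. It is a $1$-Lipschitz function of $z$. A \emph{chain} is a sequence of triples in which consecutive ones share an element of $A\cup B$.

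\smallskip
We use the Besicovitch maximal inequality \cite[Chapter 2]{Mattila}. For finite measures $\mu,\nu$ on $\CC^2$,
\begin{equation}\label{eq:max}
\nu\{x:\ \mu(B(x,\rho))>\lambda\,\nu(B(x,\rho))\text{ for some }\rho\}=O(\mu(\CC^2)/\lambda).
\end{equation}

\subsection{Cells are dense}

\begin{lemma}\label{lem:doubling}
For almost every $x\in T$ there is a finite $\kappa$ such that for all $\rho\geq0$, with $M=M(x,2\rho)$:
\begin{enumerate}
\item each element of $x$ lies in at least $M/\kappa$ triples of $T(x,\rho)$;
\item at least $M^2/\kappa$ triples are joined to $x$ by a chain in $T(x,\rho)$.
\end{enumerate}
\end{lemma}

We denote the least such $\kappa$ by $\kappa(x)$. Part (2) implies the \emph{doubling} property $M(x,2\rho)\leq\sqrt{\kappa(x)}\,M(x,\rho)$.

\begin{proof}
Fix a large finite $\lambda$. For $G\subset T$, let $G'$ be the set of $x\in G$ with the following property. For each element $e$ of $x$ and each $\rho$, the number of triples of $G\cap T(x,\rho)$ containing $e$ is at least $1/\lambda$ times the number of elements of the other classes whose lines cross $L_e$ in $B(x,\rho)$. Applying \eqref{eq:max} on each line gives $|G\setminus G'|=O(n^2/\lambda)$. Put $G_1=T'$ and $G_2=G_1'$. It suffices to treat $x=(p,q,r)\in G_2$.

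\smallskip
Some class, say $B$, has $M/3$ lines meeting $B(x,2\rho)$. So $\gtrsim M$ triples of $G_1$ containing $p$ lie within $20\rho$ of $x$. Among them, $\gtrsim M$ lie within $\eta\rho$ of a single one, $y=(p,q',r')$. Their $B$-lines cross $L_{r'}$ within $10\eta\rho$ of $y$, so $\gtrsim M$ triples containing $r'$ lie within $10\eta\rho$ of $y$. The $A$-lines of these triples make an angle $O(\eta)$ with $L_p$, which passes through $x$ and $y$. If $\eta$ is small enough, we obtain $\gtrsim M$ lines of $A$ meeting $B(x,\rho/1000)$.

\smallskip
It follows that $\gtrsim M$ triples $z=(p_z,q,r_z)$ of $G_1$ lie within $\rho/100$ of $x$. The same lines of $A$ cross $L_{r_z}$ within $\rho/5$ of $z$, so $r_z$ lies in $\gtrsim M$ triples of $T(x,\rho)$. Thus $|T(x,\rho)|\gtrsim M^2$ for all $\rho$. This gives doubling, and shows that \emph{every} class has $\gtrsim M$ lines meeting $B(x,\rho/1000)$. Part (1) follows. For (2), repeat the last count with $p_z$ and $B$ in place of $r_z$ and $A$.
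\end{proof}

\begin{lemma}\label{lem:tight}
Let $F$ be a measurable function on $T$ with values in $\mathbb N\cup\{\infty\}$ which is almost everywhere finite. For almost every $x$ and every standard $\varepsilon>0$ there is a finite $J$ such that $F\leq J$ on all but a proportion $\varepsilon$ of every cell $T(x,\rho)$. Also, if $G$ is a dense subsystem, then $|G(x,\rho)|\asymp|T(x,\rho)|$ for almost every $x\in G$ and all $\rho$.
\end{lemma}

\begin{proof}
Choose $J_i$ such that $\{F>J_i\}$ lies in an internal set of measure at most $4^{-i}$. Apply \eqref{eq:max} with $\lambda=2^{-i}$, and then the Borel--Cantelli lemma. The last assertion follows directly from \eqref{eq:max}.
\end{proof}

We refer to the first assertion as \emph{tightness}. It shows that for almost every $x$, a given null set is null in all cells at $x$ and misses the finite ones. The functions to which we apply it are defined by countably many internal conditions, so they are measurable. We call $x$ \emph{generic} if it avoids the countably many null sets which arise. We may assume that all triples in finite cells at a generic triple are generic.

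\smallskip
We will also use the following covering. Let $W$ be a set of triples on which $\kappa$ is bounded and $\rho_K>0$. Choose a maximal set of \emph{centers} $z\in W$ such that the balls $B(z,\rho_K(z)/10)$ are disjoint. Each of these balls contains $\asymp K^2$ triples. By the Lipschitz property, every $y\in W$ has a center $z$ with
\begin{equation}\label{eq:cover}
y\in B(z,\rho_K(z)/4)\subset B(y,\rho_K(y))\subset B(z,2\rho_K(z)).
\end{equation}

\begin{proposition}\label{prop:wildcells}
For any arrangement of a wild system $T$ and almost every $x$, all infinite cells $T(x,\rho)$ are wild.
\end{proposition}

\begin{proof}
Cubics refer to the realization in the definition of wildness, which need not be related to the arrangement. Fix a finite bound for $\kappa$ and an infinite $N$. Consider the triples $y$ satisfying that bound and lying on an irreducible cubic $\Gamma_y$ with the following property: for some $\rho$ with $M=M(y,\rho)\geq N$, the cubic contains $M^{0.995}$ of the elements counted by $M$. We claim that these $y$ form a null set.

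\smallskip
Consider the levels $K=n^{(10/11)^j}$, $j\geq0$. Say that $y$ is \emph{alive} at a level $K<n$ if $\rho_K(y)>0$ and $\Gamma_y$ contains $K^{0.9}$ elements whose lines meet $B(y,\rho_K(y))$. Say that it is alive at level $n$ if $\Gamma_y$ contains $n^{0.9}$ elements. Each $y$ is alive at the first level above $M$, or at level $n$.

\smallskip
Cover the triples alive at $K$ but not at $K'=K^{1.1}$ as in \eqref{eq:cover}, using $\rho_{K'}$. There are $O(n^2/K'^2)$ centers. Fix a center $z$. The cubics $\Gamma_i$ of the triples assigned to $z$ contain $k_i\geq K^{0.9}$ of the $O(K')$ elements counted by $M(z,2\rho_{K'}(z))$. Two cubics share at most nine elements and $K'=o(K^{1.8})$, so Cauchy--Schwarz gives $\sum k_i=O(K')$. Each $\Gamma_i$ has fewer than $K'^{0.9}$ elements whose lines meet $B(z,\rho_{K'}(z)/4)$, so it accounts for at most $k_iK'^{0.9}$ triples. The total is $O(n^2K'^{-0.1})$, and its sum over the levels above $N$ is $o(n^2)$.

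\smallskip
At level $n$ we have in the same way $\sum k_i=O(n)$. The number of triples on $\Gamma_i$ is at most $\min(k_i^2,o(n^2))\leq k_i\,o(n)$. This proves the claim. By underspill, the set of $y$ which have the property for some infinite $M$ is null.

\smallskip
Suppose now that a cubic contains a positive proportion of an infinite cell $T(x,\rho)$. It is irreducible, because lines contain at most $k$ points. The triples $y$ of the cell on this cubic have the above property with radius $2\rho$. For generic $x$ this contradicts Lemma \ref{lem:tight}.
\end{proof}

\subsection{Towers}
Suppose that the arrangement is a chart and that $x$ is generic. Then $T(x,0)=\{x\}$, so $M(x,0)$ is finite. The \emph{tower} $\Sigma_x$ is the countable set of triples joined to $x$ by a chain inside a finite cell at $x$. For $y\in\Sigma_x$ we have $\Sigma_y=\Sigma_x$, by doubling. For finite $K$, let
\[
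\Sigma_K(x)=\Sigma_x\cap T(x,\rho_K(x)),
\]
and let $Y_K(x)$ be the set of elements of $A\cup B$ occurring in it. For $K>M(x,0)$, the system $\Sigma_K(x)$ has $\asymp K^2$ triples and $\asymp K$ elements in each class, with constants depending only on $\kappa(x)$. We fix an integer $D$, also depending only on $\kappa(x)$, such that $M(x,30\rho_K(x))<DK$.

\smallskip
Two elements of different classes are \emph{$J$-linked} if their lines cross in a ball $B(z,t)$ with $M(z,3t)\leq J$, and $T(z,t)$ contains a chain from a triple containing one to a triple containing the other. Choose such a ball and a shortest such chain for each $J$-linked pair. The chains have length at most $J^2$. Each triple is used by at most $J^2$ of them, since all the chosen balls containing its vertex lie in the threefold dilate of the largest one.

\begin{lemma}\label{lem:link}
For generic $x$ and standard $\varepsilon>0$ there is a finite $J$ with the following property. If $M=M(x,\rho)$ is finite and larger than $J$, then all but $\varepsilon M^2$ pairs of elements of different classes of $\Sigma_x\cap T(x,\rho)$ are $J$-linked, by chains in $\Sigma_x\cap T(x,30\rho)$.
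\end{lemma}

\begin{proof}
Call a pair linked if it is $J$-linked for some finite $J$. Any two elements of $\Sigma_x$ of different classes are linked, by doubling. Among all pairs of elements of $T$, the measure of those which are linked but not $J$-linked tends to zero as $J$ grows. Apply the proof of Lemma \ref{lem:tight} to the crossing points of these pairs. It shows that at most $\varepsilon M^2$ of them cross in $B(x,10\rho)$, for a suitable $J$. For the other pairs, $B(z,3t)$ cannot contain $B(x,\rho)$ since $M>J$. Hence $B(z,t)\subset B(x,30\rho)$. One element of the pair is in $A\cup B$, so the chain lies in $\Sigma_x$.
\end{proof}

\begin{proposition}\label{prop:tower}
Let $x$ be generic. All parameters below are standard.
\begin{enumerate}
\item For each $\varepsilon>0$ there are $\delta,R>0$ such that the following holds for large $K$. If a real function $u$ satisfies $|u(p)-u(q)|\leq t$ for all but $\delta K^2$ triples of $\Sigma_{DK}(x)$, then $u$ is within $Rt$ of a constant at all but $\varepsilon K$ elements of $Y_K(x)$.
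\item For each $\delta>0$ there is $\theta>0$ such that the following holds for large $J$ and $K\geq J$. Any set $W\subset\Sigma_{DK}(x)$ with $|W|\geq\delta K^2$ has $\delta K^2/2$ members $y$ with $|W\cap\Sigma_J(y)|\geq\theta J^2$.
\item Given $J$ and a bound for $\kappa(y)$, each triple lies in a bounded number of the sets $\Sigma_J(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma \ref{lem:link} with a small $\varepsilon'$. Then $|u(p)-u(q)|\leq J^2t$ for all but $O(\varepsilon'+J^2\delta)K^2$ pairs $p\in A$, $q\in B$ in $Y_K(x)$, and the assertion follows. For (2), use tightness to discard at most $\delta K^2/4$ triples so that $\kappa$ is bounded. By \eqref{eq:cover}, the remaining $y\in W$ which fail the inequality are covered by $O(K^2/J^2)$ sets $\Sigma_J(z)$ for which it also fails. So there are $O(\theta K^2)$ of them. For (3), consider the largest of the balls $B(y,\rho_J(y))$ containing the given vertex, as above.
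\end{proof}

\section{Parallel classes}\label{sec:parallel}

A class of a chart is \emph{parallel} if the directions of its lines are infinitesimally close to each other. It is \emph{exactly parallel} if they are equal. We say that $x$ \emph{has gaps} if $\rho_{2K}(x)/\rho_K(x)$ is infinite for arbitrarily large finite $K$. In the next three lemmas, $T$ is a wild system with a chart.

\begin{lemma}\label{lem:blowup}
If a set of triples of positive measure has no gaps, then some wild system has a chart in which the classes that were parallel are exactly parallel.
\end{lemma}

\begin{proof}
There are a finite $K_1$ and a dense subsystem $G$ on which $\rho_K/\rho_{K_1}$ is finite for all finite $K$. Take a generic $x\in G$ and a large finite $K$. Rescale $B(x,\rho_K(x))$ to the unit ball and take standard parts of the lines. For each of the $\gtrsim K^2$ triples $y\in G$ in this ball, the rescaled $\rho_{K_1}(y)$ is not infinitesimal. So each limit line of these triples comes from fewer than $K_1$ elements, and each limit vertex from fewer than $K_1^2$ triples. Choosing representatives at random, we find $cK^2$ triples of $T(x,\rho_K(x))$ with a chart of the required kind, where $c>0$ does not depend on $K$. We conclude by overspill and Proposition \ref{prop:wildcells}.
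\end{proof}

\begin{lemma}\label{lem:gap}
If almost every triple has gaps, then any given class is parallel on some wild subset of $T$.
\end{lemma}

\begin{proof}
Let the class be $A$ and let $x$ be generic. By saturation there is an infinite $K=o(n)$ with $\rho_K(x)=o(\rho_{2K}(x))$. By tightness, the triples of $T(x,\rho_K(x))$ on which $\kappa$ is below a suitable finite bound involve a set $A_0$ of $\asymp K$ elements of $A$. By Lemma \ref{lem:doubling}(1), for a large finite $N$ each $p\in A_0$ lies in $3K$ triples of $T(x,2\rho_{NK}(x))$. Fewer than $2K$ of them lie in $B(x,\rho_{2K}(x)/2)$. The others form a dense, hence wild, subsystem $T_1$ of this cell.

\smallskip
Take $y$ generic in $T_1$, and an infinite cell of $T_1$ at $y$ met by $o(K)$ lines. It is wild. All lines of $A_0$ meet $B(y,2|x-y|)$, so by doubling the cell has radius $o(|x-y|)$. Its $A$-lines pass within $o(|x-y|)$ of both $x$ and $y$, so they are parallel.
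\end{proof}

\begin{lemma}\label{lem:three}
If all three classes are parallel, then a set of triples of positive measure has no gaps.
\end{lemma}

\begin{proof}
Let $G$ be a dense subsystem on which $\kappa$ is bounded. Let $x\in G$ be generic for both $T$ and $G$, and let $\Sigma$ be its tower in $G$. Suppose that $x$ has gaps in $T$, and let $K\to\infty$ through the corresponding finite values.

\smallskip
There are $\asymp K^2$ triples of $\Sigma$, and at most $4K^2$ triples of $T$, at distance $O(\rho_K(x))$ from $x$. Fix $\theta>0$ so small that at most half of the former lie within $\rho_{\theta K}(x)$. If $y$ is one of the others, then $T(y,|x-y|/4)$ has $\gtrsim K^2$ triples, uniformly in $y$ and $K$, because $y\in G$. So these $y$ occupy a bounded number of dyadic annuli about $x$. Pass to a subsequence on which the proportion of triples in each annulus converges. Rescale by the radius of the outermost annulus whose limit proportion is positive. The counting measures of these triples of $\Sigma$, divided by $K^2$, have a weak limit with compact support $Z$. This support meets that annulus, and it contains the origin by Lemmas \ref{lem:doubling} and \ref{lem:tight}.

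\smallskip
The three directions are given by linear forms with $\ell_A+\ell_B+\ell_C=0$. Let $a\in\ell_A(Z)$ and $b\in\ell_B(Z)$. There are $\gtrsim K^2$ pairs of lines of $\Sigma$ which cross near the point $z$ given by $\ell_A=a$, $\ell_B=b$. Most of them are $J$-linked in $G$, by Lemma \ref{lem:link}, and their chains use $\gtrsim K^2$ triples. If $z\notin Z$, most of these triples are at a fixed positive distance from $z$. The corresponding balls then have radius bounded below, so each such triple has a neighborhood of fixed radius met by at most $J$ lines of $G$. A bounded region contains only a bounded number of triples of this kind. Hence $z\in Z$.

\smallskip
Thus $\ell_A(Z)+\ell_B(Z)\subset-\ell_C(Z)$, and likewise for the permuted classes. Widths of compact sets add under Minkowski sums, so all three sets are points. Then $Z$ is a point, a contradiction.
\end{proof}

\begin{proposition}\label{prop:parallel}
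No wild system has a chart with two parallel classes. If some wild system has a chart with a parallel class, then some wild system has a chart with an exactly parallel class.
\end{proposition}

\begin{proof}
Two exactly parallel classes are excluded by Lemma \ref{lem:affine}. Three parallel classes are then excluded by Lemmas \ref{lem:three} and \ref{lem:blowup}. Two parallel classes lead to one of these cases by Lemma \ref{lem:blowup} or Lemma \ref{lem:gap}. With one parallel class, Lemma \ref{lem:gap} would give two, so Lemma \ref{lem:blowup} applies.
\end{proof}

We now turn to arbitrary realizations. Two linear forms $f,g$ \emph{separate} a system if the vectors can be scaled so that all $f(e),g(e)$ are finite, and $|f(e)g(e')-f(e')g(e)|\asymp1$ for any two elements $e,e'$ of a triple. The linear relation of each triple then has coefficients $\asymp1$. For a general third form $h$, the lines $f(e)X+g(e)Y+h(e)=0$ give a chart on a dense subsystem, after a linear change of coordinates.

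\begin{lemma}\label{lem:separate}
In any realization of a wild system, some dense subsystem is separated by two linear forms.
\end{lemma}

\begin{proof}
After a general projection, the elements are lines $X+m_eY=z_e$ with distinct $m_e$. We may assume that $m_p,m_q$ are always the closest two slopes of a triple. Among the ordered pairs of triples $(p,q,r),(p,q',r')$, at least half satisfy $|m_p-m_{q'}|\leq|m_p-m_q|$. Fix a $q'$ which works for a dense subsystem, and translate the slopes so that $m_{q'}=0$. On this subsystem $|m_e-m_{e'}|\asymp\max(|m_e|,|m_{e'}|)$ for any two elements of a triple.

\smallskip
Suppose that the two largest of the three moduli are comparable on a set of positive measure. By Lemma \ref{lem:atom} we may scale them to be $\asymp1$, and we are done. If the two smallest are comparable, we use $1/m$ instead. In the remaining case, after renaming the classes, all triples satisfy
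\[
m_p=o(m_r),\qquad m_r=o(m_q).
\]
We show that this is impossible.

\smallskip
The two longest sides of a triangle are comparable. So for $\asymp n^4$ choices of three triples $y,y',y''$ with the same $r$ we have $|y-y'|\asymp|y-y''|$. Fix the $A$-element $p_0$ of $y'$ and the $B$-element $q_0$ of $y''$ so that $y$ still runs over a dense subsystem. Use the coordinates
\[
U=X+m_{p_0}Y-z_{p_0},\qquad V=(X+m_{q_0}Y-z_{q_0})/m_{q_0}.
\]
Since $U(y')=V(y'')=0$, we have $|U(y)|\asymp|m_rV(y)|\neq0$. Along $L_e$,
\[
\frac{dU}{dV}=\frac{m_{p_0}-m_e}{1-m_e/m_{q_0}}.
\]
This is $o(m_r)$ for $e=p$, and its inverse is $o(1/m_r)$ for $e=q$. Let $u_p$ be the $U$-intercept of $L_p$ and let $v_q$ be the $V$-intercept of $L_q$. Then $|u_p|\asymp|U(y)|$ and $|v_q|\asymp|V(y)|$, whence
\[
\log|u_p|-\log|v_q|-\log|m_r|=O(1).
\]
Taking integer parts and passing to a dense subsystem, we get integer labels which add up to zero on each triple. They define an arrangement by three exactly parallel classes, with repeated lines.

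\smallskip
If $M(x,0)$ is finite on a set of positive measure, the labels have bounded multiplicity on a dense subsystem. Choosing representatives gives a dense group subsystem, contrary to Lemma \ref{lem:group}. Otherwise a generic cell of radius zero is wild, by Proposition \ref{prop:wildcells}. On this cell $|m_r|$ is constant up to a bounded factor. Dividing the slopes by that constant gives a chart in which $A$ and $B$ are parallel, contrary to Proposition \ref{prop:parallel}.
\end{proof}

Call a realization \emph{affine} if some linear form vanishes on $C$ and at no element of $A\cup B$. We distinguish two cases, once and for all.

\smallskip
$\bullet$ If some wild system has an affine realization, for some ordering of its classes, we call only the affine realizations \emph{admissible}.

$\bullet$ Otherwise we call all realizations admissible.

\smallskip
In either case, if wild systems exist, then one of them has an admissible realization.

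\begin{proposition}\label{prop:ratio}
Consider an admissible realization of a wild system, and two linear forms $f,g$. For almost every triple, $f(p)=0$ if and only if $f(q)=0$, and $|f(p)g(q)|\asymp|f(q)g(p)|$.
\end{proposition}

\begin{proof}
It suffices to find a set of good triples of positive measure in each dense subsystem. By Lemma \ref{lem:separate} we may thus assume that two forms $g_0,g_1$ separate the system, and scale the vectors accordingly. We show that $|f(p)|\asymp|f(q)|$ almost everywhere, for every $f$. If not, we may assume that $f(q)\neq0$ and $f(p)=o(f(q))$ on a dense subsystem. Then $|f(q)|\asymp|f(r)|$, and by Lemma \ref{lem:atom} we may take both to be $\asymp1$.

\smallskip
In the affine case, let $h$ be the form vanishing on $C$. We may assume in the same way that $|h(p)|\asymp|h(q)|\asymp1$. Then $f,h$ separate the system, with $A$ and $C$ parallel. In the other case, take a standard combination $h$ of $g_0,g_1$ which is $\asymp1$ on a dense subsystem. Then $f,h$ separate it, with $A$ parallel. Both conclusions contradict Proposition \ref{prop:parallel}, since a chart with an exactly parallel class is an affine realization.
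\end{proof}

\begin{lemma}\label{lem:curve}
Consider a planar realization of a wild system which is a linear image of an admissible one. No curve of finite degree contains the class $A$, or the class $B$, of a dense subsystem.
\end{lemma}

\begin{proof}
Suppose that $A$ lies on such a curve. By Lemma \ref{lem:separate} we may assume that the realization is a chart. In every wild cell the slopes of $A$ have infinitely many standard parts. Otherwise $A$ would be parallel on a dense subsystem of the cell, contrary to Proposition \ref{prop:ratio}.

\smallskip
Choose $q$ lying in $\asymp n$ triples, almost all generic, and an affine parameter $t$ on $L_q$. The slope $m$ of a line of $A$ and its crossing point $t$ satisfy a nonzero polynomial $F(m,t)$ of finite degree $d$. Choose $d+1$ triples $x_i$ containing $q$ at random, and put $\rho_i=\rho_{\sqrt n}(x_i)$. By doubling, almost surely $\rho_i=o(|x_i-x_j|)$ for all $j\neq i$.

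\smallskip
Rescale $t$ about $x_i$ by $\rho_i$, and normalize $F$ to have largest coefficient $1$. Its standard part is nonzero, and has zeros with infinitely many values of $m$. So for all but finitely many standard $m$, the polynomial $F(m,\cdot)$ has a root within $O(\rho_i)$ of $x_i$. It then has $d+1$ distinct roots for infinitely many $m$. This forces $F=0$, a contradiction.
\end{proof}

\section{Rigidity of towers}\label{sec:rigid}

Suppose that wild systems exist. We fix one, $T$, together with an admissible realization and, by Lemma \ref{lem:separate}, a chart. Each triple satisfies a relation
\begin{equation}\label{eq:relation}
ap+bq+cr=0,\qquad abc\neq0.
\end{equation}
The coefficients label the edges of the incidence graph between elements and triples. The \emph{holonomy} of a cycle in this graph is the alternating product of its labels. It does not change when vectors or relations are rescaled. After rescaling along a spanning forest, every coefficient is $1$ or a holonomy.

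\smallskip
Let $x$ be generic. The coordinates of the elements of $\Sigma_x$ generate a countable field, which we embed in $\CC$. The tower is now an ordinary countable object, and we may take its nonstandard extension. This defines $\Sigma_K(x)$ and $Y_K(x)$ for infinite $K$. These systems are wild, since by Proposition \ref{prop:wildcells} and underspill the largest proportion of $\Sigma_K(x)$ on a cubic tends to zero as $K\to\infty$. Tightness and Proposition \ref{prop:tower} carry over by transfer. In particular, for infinite $K$ and internal $u$:
\begin{equation}\label{eq:majority}
\begin{array}{c}
\text{if $u(p)=u(q)$ for almost every triple of $\Sigma_{DK}(x)$,}\\
\text{then $u$ is almost everywhere constant on $Y_K(x)$.}
\end{array}
\end{equation}

Let $V_x$ be the vector space generated by the elements of $\Sigma_x$, subject only to the relations \eqref{eq:relation}. It maps to the given realization, so it is itself an admissible realization. We use this realization from now on. For finite $J$, the linear relations among the elements of $\Sigma_J(y)$ follow from the triples of some finite $\Sigma_{J'}(y)$. After scaling, the coordinates of these elements in a basis chosen among them are therefore rational functions over $\QQ$ of the holonomies of $\Sigma_{J'}(y)$. The degrees of these functions are bounded in terms of $|\Sigma_{J'}(y)|$.

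\begin{lemma}\label{lem:span}
There is a subspace $E\subset V_x$ of finite dimension $s\geq3$ such that, as $K\to\infty$, all but $o(K)$ elements of $Y_K(x)$ lie in $E$, while each hyperplane of $E$ contains $o(K)$ of them, uniformly. The subspace is the same for all $y\in\Sigma_x$.
\end{lemma}

\begin{proof}
Let $K$ be infinite. Given a subspace, apply Proposition \ref{prop:ratio} to a general form vanishing on it. By \eqref{eq:majority}, the subspace contains almost all or almost none of $Y_K(x)$. So a subspace $E_K$ of least dimension containing half of $Y_K(x)$ contains almost all of it, and its hyperplanes contain almost none. By underspill the same holds for finite $K$, with errors $o(K)$ as $K\to\infty$. Since $Y_K\subset Y_{K+1}$, the intersection $E_K\cap E_{K+1}$ contains too many elements to be a proper subspace of either. Thus $E_K$ is eventually constant. The same comparison applies to $Y_K(x)\subset Y_{DK}(y)$ for large $K$. Finally $s\geq3$, because distinct triples span distinct planes.
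\end{proof}

\begin{proposition}\label{prop:algebraic}
For generic $x$, all holonomies of $\Sigma_x$ are algebraic numbers.
\end{proposition}

\begin{proof}
Suppose not. Then for every $y\in\Sigma_x$ some finite $\Sigma_{J'}(y)$ has a transcendental holonomy. Fix an infinite $K$. The coordinates and coefficients of $\Sigma_{K^2}(x)$, together with the form vanishing on $C$ in the affine case, generate the function field of a variety over $\QQ$. We restrict them to a general complex curve in this variety. This gives an admissible realization over the function field $\mathbb F$ of a smooth complete curve $\mathcal X$. We arrange that nonzero minors of the matrices of coordinates and of coefficients stay nonzero, and that transcendental holonomies become nonconstant. All of this is internal, and $E$ now denotes the specialized space.

\smallskip
\emph{Step 1: valuations.} Let $w\in\mathcal X$ and let $f,g$ be nonzero forms on $E$. Evaluate the realization at a point so close to $w$ that any difference in order of vanishing gives an infinite ratio. By Proposition \ref{prop:ratio} and \eqref{eq:majority}, the order $\ord_w(f(e)/g(e))$ is constant for almost all $e\in Y_K(x)$. The value is the same on $Y_{NK}(x)$ for all finite $N$. So there is an integer-valued ultrametric valuation $\nu_w$ on $E^*$, unique up to an additive constant, with
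\begin{equation}\label{eq:nu}
\nu_w(f)-\nu_w(g)=\ord_w\big(f(e)/g(e)\big)\quad\text{for almost every }e.
\end{equation}

These valuations can be read off from finite cells. Indeed, the argument just given applies to every infinite level $J$ of the tower of a generic $y$, and to every admissible realization of $\Sigma_{DJ}(y)$ over the function field of a curve with the same linear dependences as in $V_y$. By underspill, given $\varepsilon>0$ there is a finite $J_0(y)$ such that for all $J\geq J_0(y)$ and all such realizations, $\ord_w(f/g)$ is constant at all but $\varepsilon J$ elements of $Y_J(y)$. If $\varepsilon$ is small in terms of $\kappa(y)$, the values for $J$ and $J+1$ agree. Letting $J$ run up to $DK$, we see that for $y\in\Sigma_K(x)$ they equal $\nu_w(f)-\nu_w(g)$.

\smallskip
By tightness and Proposition \ref{prop:tower}(3), there are finite $J\leq J'$ and an internal set $G\subset\Sigma_K(x)$ of positive measure, on which $\kappa$ is bounded, such that every $y\in G$ has the following properties:
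\begin{itemize}
\item $\Sigma_J(y)$ lies in $E$, and its linear relations follow from $\Sigma_{J'}(y)$;
\item for all $w,f,g$, the elements of $Y_J(y)$ which satisfy \eqref{eq:nu} span $E$;
\item $\Sigma_{J'}(y)$ has a nonconstant holonomy.
\end{itemize}
Let $H(y)\geq1$ be the largest degree of the holonomy of a simple cycle of $\Sigma_{J'}(y)$, and let $H_0=\min_{y\in G}H(y)$.

\smallskip
\emph{Step 2: heights.} For $y\in G$ there are coordinates $f_1,\dots,f_s$ on $E$ in which the suitably scaled vectors of $\Sigma_J(y)$ have entries of degree $O(H(y))$. Let $\delta_w$ be the largest value of $|\ord_w|$ on their nonzero minors, so that $\sum_w\delta_w=O(H(y))$. The second property and Cramer's rule give
\[
\Big|\nu_w\Big(\sum\alpha_if_i\Big)-\nu_w(f_1)-\min_i\ord_w\alpha_i\Big|\leq3\delta_w .
\]
Normalize all $\nu_w$ to vanish on one fixed form. Then the lattices $\{\nu_w\geq0\}$ define a vector bundle $\cE$ on $\mathcal X$ with generic fiber $E^*$. Up to a twist, it lies between $\cO(-\Delta)^s$ and $\cO(\Delta)^s$, where $\deg\Delta=O(H(y))$. Using a $y$ with $H(y)=H_0$, we twist $\cE$ so that
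\[
\cO^s\subset\cE,\qquad\deg\cE=O(H_0).
\]

Each element $e\in E$ defines a quotient line bundle $\cL_e$ of $\cE$, of nonnegative degree. Put $\lambda(e)=\deg\cL_e+H_0$, and let $\lambda(y)$ be the maximum over the three elements of $y$. The number $\deg\cL_e-\deg\cE/s$ does not depend on the twist, so
\begin{equation}\label{eq:height}
\lambda(y)=O(H(y))\qquad\text{for }y\in G.
\end{equation}

Let $c_w(e,e')$ be the length at $w$ of the cokernel of $\cE\to\cL_e\oplus\cL_{e'}$. It is the order to which the two points agree at $w$. Put $c(e,e')=\sum_wc_w(e,e')$, so that $c(e,e')\leq\lambda(e)+\lambda(e')$. For a triple, the three pairs define the same rank two quotient of $\cE$, which gives
\begin{equation}\label{eq:difference}
\lambda(p)-\lambda(q)=c(p,r)-c(q,r),
\end{equation}
and similarly for the other pairs. If the vectors are primitive at $w$, the coefficients in \eqref{eq:relation} have orders $c_w(q,r)$, $c_w(p,r)$, $c_w(p,q)$, up to a common shift. Write $c(y)=c(p,q)+c(q,r)+c(r,p)$. It follows that
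\begin{equation}\label{eq:holonomy}
H(y)\leq\sum_{z\in\Sigma_{J'}(y)}c(z)\qquad\text{whenever $\Sigma_{J'}(y)$ lies in $E$.}
\end{equation}

\smallskip
\emph{Step 3: for each finite $N$, almost every $y\in\Sigma_{NK}(x)$ satisfies $c(y)=o(\lambda(y))$.} We first note that at every $w$, each hyperplane of the fiber of $\cE^*$ contains the reductions of only $o(K)$ elements of $A\cup B$. To see this, apply \eqref{eq:nu} to a local basis of $\cE$ whose first member defines the hyperplane. Consequently only $o(K^2)$ triples have an element with a prescribed reduction at $w$. Indeed, if that element is $r$, then for almost every $q$ the reduction of $p$ must lie on a prescribed line, and $s\geq3$.

\smallskip
Next, an element lying in two triples is the intersection of two lines spanned by four other elements. The degree of $\cL_e$ differs by $O(H_0)$ from the usual height of $e$ in the coordinates $\cO^s$. So the value of $\lambda$ at this element is at most a constant times the sum of its values at the other four. Hence in almost every triple the two largest values of $\lambda$ are comparable.

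\smallskip
Suppose that the assertion of this step fails. By Lemma \ref{lem:atom} there are a number $h\geq1$, a standard $\theta>0$ and a pruned dense subsystem on which $\lambda\leq h$ and $c(p,e)\geq\theta h$. Here $e$ is the element of the triple in a second fixed class, and we exchange $A$ and $B$ if necessary. In this subsystem only $o(K)$ elements have a prescribed reduction at any $w$.

\smallskip
Fix a large finite $d$ and put $m=\lfloor d^2/4\rfloor$. Three general constant combinations of the sections $\cO^s\subset\cE$ give a planar realization. Let $W$ be the space of forms of degree $d$ in these three sections, so that $\dim W\geq2m$. Given $e_1,\dots,e_m$, the kernel of
\[
W\otimes\cO\longrightarrow\bigoplus_i\cL_{e_i}^{\otimes d}
\]
has rank at least $m$ and degree at least $-mdh$. On some finite cover of $\mathcal X$ it has a line subbundle of degree at least $-dh-1$, where degrees are divided by the degree of the cover. Otherwise a twist of its dual would be a nef bundle of negative degree, which is impossible \cite[Chapter 6]{Laz}.

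\smallskip
This subbundle defines a plane curve over $\overline{\mathbb F}$ through $e_1,\dots,e_m$. Suppose that $p$ is not on this curve. Evaluation at $p$ gives a nonzero section of a line bundle of degree at most $3dh$, which vanishes at $w$ to order at least $c_w(p,e_i)$ for every $i$. Therefore
\begin{equation}\label{eq:siegel}
\sum_w\max_ic_w(p,e_i)\leq3dh .
\end{equation}
By Lemma \ref{lem:curve}, applied over $\overline{\mathbb F}\simeq\CC$, the curve contains only $o(K)$ of the elements $p$.

\smallskip
Now choose $p$ at random, and choose $e_1,\dots,e_m$ independently among its partners. This distribution has bounded density with respect to the uniform one, so \eqref{eq:siegel} holds almost surely. For each $p$ and $w$, the probability that $c_w(p,e_j)>0$ is infinitesimal. So for $i\neq j$ the expectation of $\sum_w\min(c_w(p,e_i),c_w(p,e_j))$ is $o(h)$. The left side of \eqref{eq:siegel} is thus almost surely at least $m\theta h-o(h)$. This is a contradiction for large $d$.

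\smallskip
\emph{Step 4: conclusion.} For almost every $y\in G$, each $z\in\Sigma_{J'}(y)$ is joined to $y$ by a finite chain of triples which lie in $E$ and satisfy Step 3. This follows from tightness and Proposition \ref{prop:tower}(3). By \eqref{eq:difference} we have $\lambda(z)\asymp\lambda(y)$. Then \eqref{eq:holonomy} gives $H(y)=o(\lambda(y))$, which contradicts \eqref{eq:height}.
\end{proof}

\section{Towers over number fields}\label{sec:number}

We keep the notation of Section \ref{sec:rigid}. By Proposition \ref{prop:algebraic}, the space $V_x$ and the suitably scaled elements are defined over $\overline\QQ$. In this section $w$ denotes a place of $\overline\QQ$. The letter $S$ denotes a finite set of places of $\QQ$ containing $\infty$, and $w\notin S$ means that $w$ does not lie over $S$.

\begin{lemma}\label{lem:places}
Let $x$ be generic and let $\varepsilon>0$ be small and standard. There are a number field $F$, a finite set $S$, and finite $R'$ and $K_0$, such that for all $K\geq K_0$:
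\begin{enumerate}
\item all but $\varepsilon K$ elements of $Y_K(x)$ are $F$-rational points of $\PP(E)$, in fixed coordinates;
\item for all $w$ and all nonzero forms $f,g$ on $E$, the function $\log|f/g|_w$ is within $R'$ of a constant at all but $\varepsilon K$ elements of $Y_K(x)$. If $w\notin S$, one may take $R'=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\delta$ and $R$ from Proposition \ref{prop:tower}(1), and $\theta$ from Proposition \ref{prop:tower}(2). By tightness and Lemma \ref{lem:span}, there are a finite $J$ and a finite list of configurations with algebraic coordinates, such that all but $\delta K^2/4$ triples $y\in\Sigma_{DK}(x)$ have two properties. First, the part of $Y_J(y)$ in $E$ spans $E$ and is projectively equivalent to a member of the list. Second, for any $2s$ hyperplanes of $E$, fewer than $\theta J^2$ triples of $\Sigma_J(y)$ have $p$ or $q$ outside $E$ or in one of the hyperplanes. Parts (2) and (1) of Proposition \ref{prop:tower} now give the following, for all $K$ beyond some $K_0$.

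\smallskip
$(*)$ \emph{Suppose that for each such $y$, the function $u$ varies by at most $t$ on $Y_J(y)\cap E$ outside some $2s$ hyperplanes. Then $u$ is within $Rt$ of a constant at all but $\varepsilon K$ elements of $Y_K(x)$.}

\smallskip
Let $F$ contain the coordinates of the list and of $Y_{K_0}(x)\cap E$, and let $u$ be the indicator function of the $F$-rational points. If the $F$-rational points of $Y_J(y)\cap E$ contain a projective frame, then all its points are $F$-rational. Otherwise they lie in $s$ hyperplanes. So $(*)$ applies with $t=0$: the rational points make up at most $\varepsilon K$, or all but $\varepsilon K$, elements of $Y_K(x)$. The second alternative holds at $K_0$. Since the sets $Y_K(x)$ increase and have size $\asymp K$, it persists. This proves (1).

\smallskip
For (2), consider a member of the list and the maximum norm $\|f\|_w$ in its coordinates. By Cramer's rule there is a constant $R_1$ such that $|f(e)|_w\leq R_1\|f\|_w$ for all $e$, while the elements with $|f(e)|_w<\|f\|_w/R_1$ lie in a hyperplane. Outside a finite set $S$, all nonzero minors are units and one may take $R_1=1$. Now apply $(*)$ to $u=\log|f/g|_w$.
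\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Fix a generic $x$ and an infinite $K$. We will find a dense group subsystem of the wild system $\Sigma_K(x)$, contrary to Lemma \ref{lem:group}. Fix a bound for $\kappa(y)$ which holds on most of $\Sigma_K(x)$, and then a small $\varepsilon$.

\smallskip
Apply Lemma \ref{lem:places} to each $y\in\Sigma_x$ satisfying this bound. We enlarge $K_0(y)$ so that at most $\varepsilon K_0(y)$ elements of $Y_{K_0(y)}(y)$ lie outside $E$, or in any one hyperplane. We then enlarge $S(y)$ so that all nonzero minors of the part of $\Sigma_{K_0(y)}(y)$ in $E$ are units outside $S(y)$, in some choice of coordinates and scalings.

\smallskip
Let $w\notin S(x)\cup S(y)$. The majority value of $|f/g|_w$ on $Y_J(y)$ is the same for consecutive $J\geq K_0(y)$. For large $J$ it equals the corresponding value for $x$. For $J=K_0(y)$ it equals $\|f\|_w/\|g\|_w$ in the coordinates chosen for $y$. So the maximum norms attached to $x$ and to $y$ are proportional. Let $N_w$ be the norm on $E$ attached to $x$. If $y$ lies in $E$, its relation has unit coefficients in its own coordinates, and we obtain
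\begin{equation}\label{eq:units}
|a|_wN_w(p)=|b|_wN_w(q)=|c|_wN_w(r).
\end{equation}
By tightness and Lemma \ref{lem:places}(1), there are a standard $S$, a standard number field $F$, and a dense subsystem of $\Sigma_K(x)$ whose points are $F$-rational and whose triples satisfy \eqref{eq:units} for all $w\notin S$.

\smallskip
Next let $w$ extend one of the finitely many places of $F$ over $S$. Take general forms $f,g$, scale the vectors so that $g=1$, and put $m_e=f(e)$. The coefficients in \eqref{eq:relation} are then $m_q-m_r$, $m_r-m_p$ and $m_p-m_q$. Let $\mu(z)$ be the median of $|m_e-z|_w$ over $Y_K(x)$. By Lemma \ref{lem:places}(2), applied to $f-zg$ and $g$ for every standard $\varepsilon$, we have $|m_e-z|_w\asymp\mu(z)$ for almost every $e\in Y_K(x)$. So almost every triple satisfies
\[
|a|_w\asymp|b|_w\asymp\mu(m_r),\qquad|c|_w\asymp\mu(m_p)\asymp\mu(m_q).
\]
By Lemma \ref{lem:atom} we may assume that $|c|_w\asymp\mu_0$ for a constant $\mu_0$. Put $N_w(p)=N_w(q)=1$ and $N_w(r)=\mu(m_r)/\mu_0$. Then \eqref{eq:units} holds up to finite factors. We do this for each of these places in turn.

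\smallskip
By Lemma \ref{lem:atom} we may also assume that the incidence graph has radius at most four. After scaling along a tree of shortest paths, each coefficient is $1$ or the holonomy of a cycle of length at most eight. Such a holonomy lies in $F$. The factors $N_w$ cancel around a cycle, so it is a unit outside $S$ and is bounded at the places over $S$. By Northcott's theorem there are only finitely many such numbers. Hence $(a,b,c)$ is constant on a dense subsystem. The values of a general linear form on the vectors $ap$, $bq$, $cr$ make it a group system.
\end{proof}

\section{Ordinary lines and the orchard problem}\label{sec:app}

By underspill, it is enough to prove Theorems \ref{thm:orchard} and \ref{thm:ordinary} for an internal set $P$ of infinite size $n$, with $\varepsilon$ infinitesimal. Put
\[
\Delta=\binom n2-3t_{\geq3}=t_2+\sum_{m\geq4}\Big(\binom m2-3\Big)t_m .
\]
Let $Q$ be a cubic coset containing $e$ flexes, so that $e\in\{0,1,3,9\}$. Its ordinary lines are the tangent lines joining $s$ and $-2s$, for $s\in Q$ with $3s\neq0$. Thus for $Q$ we have
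\begin{equation}\label{eq:coset}
\Delta=t_2=|Q|-e .
\end{equation}

\begin{proposition}\label{prop:near}
Suppose that $\Delta=O(n)$, or that $t_2=o(n^2)$ and at most $k$ points of $P$ are collinear. Then $P$ differs from a cubic coset in $o(n)$ points.
\end{proposition}

\begin{proof}
At most countably many irreducible cubics contain a positive proportion of $P$. Their intersections are finite, so these proportions satisfy $\sum\theta_i\leq1$. We claim that almost every pair of points lies on one of these cubics. Otherwise there are $\asymp n^2$ collinear triples, each containing a pair which does not. If $\Delta=O(n)$, we may take them on $3$-point lines. Only $O(n/k)$ points then lie on lines with more than $k$ points, and for large finite $k$ we may delete these points and keep $\asymp n^2$ of the triples. In both cases Theorem \ref{thm:dense} gives a contradiction. Hence $\sum\theta_i^2=1$, and one irreducible cubic $\Gamma$ contains all but $o(n)$ points of $P$.

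\smallskip
Let $X$ be the set of smooth points of $\Gamma$ in $P$. Each other point of $P$ is collinear with $O(n)$ pairs from $X$. So $-a-b\in X$ for all but $o(n^2)$ pairs $a,b\in X$. If all but $o(n^2)$ sums from two sets of size $n+o(n)$ lie in a third set of that size, then the three sets differ in $o(n)$ elements from cosets $H+s$, $H+s'$, $H+s+s'$ of a finite subgroup \cite[Proposition A.5]{GT}. Applying this to $X,X,-X$ gives the result.
\end{proof}

Let $Q\subset\Gamma$ be this coset. It consists of torsion points, and $\Gamma$ is smooth or nodal. Call a point $z\notin\Gamma$ \emph{special} if $\Gamma$ is smooth and the lines through $z$ cut out the orbits of an automorphism $\sigma(s)=\omega s+c$, where $\omega$ is a fixed group automorphism of order three. These points have no analogue for real cosets. The relation $s+\sigma s+\sigma^2s=0$ gives $(2+\omega)c=0$, so there are at most three special points. The only tangent lines through a special point are the flex tangents at the three fixed points of $\sigma$. Different special points give different flexes.

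\begin{lemma}\label{lem:off}
If $z\notin\Gamma$ is not special, then $O(1)$ lines through $z$ contain two points of $Q$.
\end{lemma}

\begin{proof}
Let $\Gamma^\circ$ be the smooth locus and let $\pi$ be the projection from $z$, of degree three. Consider the curve $\pi(s)=\pi(s')$ in $\Gamma^\circ\times\Gamma^\circ$, without its diagonal component. It has bounded degree. By the uniform Manin--Mumford theorem, it has $O(1)$ torsion points unless one of its components $Z$ is a coset of an algebraic subgroup. See \cite{GGK} for smooth $\Gamma$ and \cite{BS} for nodal $\Gamma$. Such a $Z$ is an unramified cover of $\Gamma^\circ$, of degree one or two.

\smallskip
Suppose that the degree is two. A fiber $s+2s'$ of $\pi$ with distinct $s,s'\in\Gamma^\circ$ would make $Z$ ramified over $s$. So at most one local monodromy of $\pi$, the one at the image of the node, is a transposition. By parity none is. Then $\pi$ is a Galois cover and every component has degree one, a contradiction.

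\smallskip
So $Z$ is the graph of an automorphism $\sigma$ of order three with quotient map $\pi$. If $\Gamma$ is smooth, then $\sigma$ is not a translation, and $z$ is special. If $\Gamma$ is nodal, then $\sigma$ is a rotation of $\CC^*$, so $\pi$ separates $0$ and $\infty$. This is impossible, since both map to the node.
\end{proof}

Let $m=o(n)$ be the size of the symmetric difference $P\mathbin\triangle Q$. Each non-special $z\in P\mathbin\triangle Q$ lies on at least $n/2-o(n)$ ordinary lines of $P$ which contain no other point of $P\mathbin\triangle Q$ and are not tangent to $\Gamma$. Indeed, the last two conditions exclude $m+O(1)$ lines through $z$, and there are three cases.

\smallskip
$\bullet$ If $z\in Q\setminus P$, then $|Q|/2-O(1)$ lines through $z$ contain two other points of $Q$.

$\bullet$ If $z\in\Gamma\setminus Q$, then no line through $z$ contains two points of $Q$.

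$\bullet$ If $z\notin\Gamma$, we use Lemma \ref{lem:off}.

\begin{proof}[Proof of Theorem \ref{thm:ordinary}]
We have just seen that $t_2\geq(m-3)(n/2-o(n))$, which proves (1).

\smallskip
For (2), assume that $t_2\leq n$. Then $m\leq6$, so all but $O(1)$ of the tangent lines counted in \eqref{eq:coset} are ordinary for $P$. A non-special point of $P\mathbin\triangle Q$ would give $t_2\geq3n/2-o(n)$. Hence $P$ consists of $Q$ and $m\leq3$ special points, and all the tangent lines counted in \eqref{eq:coset} remain ordinary. If $e\leq3$, then $t_2\geq n-m-e\geq n-6$. If $e=9$, each special point lies on three ordinary flex tangents, so $t_2\geq n-9+2m$. Thus $t_2\geq n-9$, with equality exactly when $P=Q$ contains the nine flexes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orchard}]
A cubic coset of size $n$ which contains a flex is a subgroup for that choice of origin, so $e\leq\gcd(n,9)$. Equality is attained by $\ZZ/n\ZZ$ if $9\nmid n$, and by $\ZZ/3\ZZ\times\ZZ/(n/3)\ZZ$ if $9\mid n$. The stated inequality is equivalent to $\Delta\geq n-\gcd(n,9)$. By \eqref{eq:coset}, it remains to show that $\Delta\leq n$ forces $P$ to be a cubic coset.

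\smallskip
Proposition \ref{prop:near} applies and $t_2\leq n$. As in the previous proof, which used the bound $k$ only through that proposition, $P$ consists of $Q$ and at most three special points. A line containing a special point and two points of $Q$ contains a third point of $Q$. So each of the at least $|Q|/3$ lines joining a special point of $P$ to $Q$ is ordinary or has at least four points, apart from $O(1)$ exceptions. Together with the tangent lines, this would give $\Delta\geq4n/3-O(1)$. Hence $P=Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modular}]
An abelian group of squarefree order is cyclic, and every realization of $\cT_n$ has the same number of $3$-point lines. So (1) follows from Theorem \ref{thm:orchard} and \cite{BR}.

\smallskip
For (2), suppose that $t_2\leq\varepsilon n^2$ with $\varepsilon$ small. By Theorem \ref{thm:ordinary}, the set $P$ contains more than half of a cubic coset $H+s$ with $|H|\geq n/2$. The cubic is then defined over the given number field, and every element of $H$ is a difference of two rational points. If the cubic is smooth, Merel's theorem \cite{Merel} bounds $|H|$ in terms of $d$. If it is nodal, $H$ is a group of roots of unity in a field of degree at most $2d$, and its order is bounded as well.
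\end{proof}

\end{document}
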